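# Everlasting solitons in the thermal equilibrium of a one-dimensional Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equilibrium classical field of an infinite, uniform, repulsive 1D Bose gas contains a positive density of solitons that never decay. They are the localized eigenstates of the Lax operator. At every temperature each one moves with a deterministic mean velocity, which we find in closed form, and strays from a straight line at most diffusively. At low temperature a typical slow one appears in the field as a dark soliton for all but a small fraction of its infinite life. A typical deep dip in a single snapshot, however, is a cusp made of two shallower solitons. Counting dips therefore overestimates the number of deep solitons by an exponentially large factor.

---

Dark solitons are density notches that cross a repulsive Bose gas without changing shape. They are usually made on purpose, but Karpiuk *et al.* [1] saw them arise unaided in simulations of thermal equilibrium. Later studies compared their statistics with Lieb's Type II excitations [2] and sought them in the structure factor [3]. Lax eigenvalues have also been used to count solitons in excited states [4]. This evidence is numerical and covers finite times. Here we prove that individual thermal solitons survive forever, and we determine how they move.

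For integrable systems, kinetic theory predicts that a quasiparticle in a dense gas has an effective velocity fixed by integral equations [5]. Such equations have been written for the classical Bose field [6]. The closest rigorous results concern the Toda lattice, whose quasiparticles are located by localized Lax eigenvectors [7]. Aggarwal proved their velocity law for small values of a thermal parameter [8], and their fluctuations were treated in Ref. [9]. Soliton positions and velocities in Korteweg–de Vries gases are studied in Ref. [10]. We know of no corresponding theorem for a thermal Bose field.

We take the definition of a quasiparticle from Ref. [7], but use no scattering relation. Instead we follow the flow that transports the eigenfunction and read its velocity from the eigenfunction's distant tail. All proofs are in the Supplementary material.

Consider the Gross–Pitaevskii equation and its Gibbs measure $\propto e^{-H/T}$ on the whole line, with no momentum cutoff:

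$$
i\psi_t=-\psi_{xx}+2(\rho-\mu)\psi,\qquad H=\int\big[|\psi_x|^2+(\rho-\mu)^2\big]dx,\qquad \rho=|\psi|^2 . \tag{1}
$$

For $\mu=1$ the unit of length is the healing length and the speed of sound is 2. In the notation of Ref. [1], $T=\tau/\sqrt\gamma$, so the quasicondensate is $T\ll1$. A *thermal state* is any random continuous weak solution of (1) that is stationary in space and time and has the Gibbs law at fixed time. Its averages are written $\langle\cdot\rangle$.

The Lax operator [11] and its eigenvalue equation for a vector $(f,\bar f)$ are

$$
L=\begin{pmatrix}-i\partial_x&i\psi\\-i\bar\psi&i\partial_x\end{pmatrix},\qquad f_x=i\lambda f+\psi\bar f . \tag{2}
$$

For $\mu=1$, the dark soliton with eigenvalue $\lambda\in(-1,1)$ is

$$
S_\lambda(x)=\nu\tanh\nu x+i\lambda,\qquad \nu=\sqrt{1-\lambda^2}.
$$

It has velocity $2\lambda$, depth $\nu^2$ and energy $E_s(\lambda)=\frac83\nu^3$, and its eigenfunction satisfies $|f|^2\propto\operatorname{sech}^2\nu x$.

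In a thermal state we call each normalized eigenfunction $f_j$ a soliton and put $p_j=|f_j|^2$. A *world line* of the soliton is a curve $X(t)$ along which $\int_{-\infty}^{X(t)}p_j\,dx$ is constant. For a compact interval $I$ of positive length, define

$$
n(I)=\Big\langle\sum_{\lambda_j\in I}p_j(0,0)\Big\rangle,\qquad
\langle G\rangle_I=\frac1{n(I)}\Big\langle\sum_{\lambda_j\in I}p_j(0,0)\,G(\psi,\lambda_j)\Big\rangle . \tag{3}
$$

Thus $n(I)$ is the number of solitons per unit length with eigenvalue in $I$. The second formula defines a probability $Q_I$, which describes a typical such soliton and its world line through the origin.

One function fixes the motion. Let $\varphi(\rho)$ be the ground state of the quartic oscillator

$$
-T(\rho\varphi')'+T^{-1}(\rho-\mu)^2\varphi=e_0\varphi,\qquad \varphi(0)=1 .
$$

Up to normalization, $\varphi^2$ is the probability density of $\rho$. Put $F(z)=\int_0^\infty\varphi(\rho)e^{z\rho/T}d\rho$ and

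$$
\kappa(\lambda)=\frac T2\,\partial_\mu\ln|F(-2i\lambda)|,\qquad
\boxed{\,v(\lambda)=-\frac{\partial_\lambda\ln|F(-2i\lambda)|}{\partial_\mu\ln|F(-2i\lambda)|}\,} \tag{4}
$$

**Theorem 1.** *For every $T>0$, every real $\mu$ and every thermal state:*

*(a) Almost surely, $L$ at $t=0$ has pure point spectrum, and $f_j$ decays exponentially at the rate $\kappa(\lambda_j)>0$. For every $I$, $0<n(I)<\infty$.*

*(b) Almost surely, the eigenvalues are the same at all times, and every world line of every soliton obeys $X(t)/t\to v(\lambda_j)$.*

*(c) Solitons do not spread: under $Q_I$, the law of $p_j(X(t)+\cdot\,,t)$ is independent of $t$. For all $K>0$,*

$$
\limsup_{t\to\infty}Q_I\big(|X(t)-v(\lambda_j)t|>K\sqrt t\,\big)\le C_I/K .
$$

The function $v$ is continuous and odd, so arbitrarily slow solitons exist at every temperature. The order $\sqrt t$ is the one expected from random collisions [8,9]. Related special functions give the Lax spectra of the Toda and Ablowitz–Ladik lattices [8,12].

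Are these spectral objects the notches seen in Ref. [1]? At low temperature they are. Set $\mu=1$ and $I=[\lambda_0,\lambda_*]$ with $0\le\lambda_0<\lambda_*<1$; left movers follow by reflection. Given $\epsilon,R,R_0$, call a soliton *visible* at time $t$ if, for some phase $\omega$ and some $x_0$ within $R_0$ of $X(t)$,

$$
|\psi(x,t)-e^{i\omega}S_{\lambda_*}(x-x_0)|<\epsilon\qquad\text{for }|x-x_0|\le R .
$$

**Theorem 2.** *As $T\to0$,*

$$
T\ln n(I)\to-E_s(\lambda_*),\qquad \langle|v(\lambda_j)-2\lambda_*|\rangle_I\to0 .
$$

*For each $\epsilon>0$ there is an $R_0$ such that the following holds for each $R$ and all sufficiently small $T$. With $Q_I$-probability at least $1-\epsilon$, the soliton is visible for a long-time fraction of at least $1-\epsilon$.*

Time goes to infinity here at fixed $T$, so the statement covers infinitely many collisions.

It is natural to ask the converse: is a deep dip in one image a soliton of that depth? Typically it is not.

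**Theorem 3.** *Let $\mu=1$ and $0<r<1$. As $T\to0$,*

$$
T\ln\Pr\Big(\min_{[0,1]}|\psi|\le r\Big)\to-E_d(r),\qquad E_d(r)=\tfrac43(1-r)^2(2+r)<E_s(r).
$$

*Conditioned on this event, the field concentrates, locally uniformly, on the cusps $e^{i\omega}\tanh(|x-x_0|+\operatorname{artanh}r)$ with $x_0\in[0,1]$. A cusp has exactly two Lax eigenvalues in $(-1,1)$, namely*

$$
\pm\sqrt{1-\nu_d^2},\qquad \nu_d=\tfrac12\big(\sqrt{2-r^2}-r\big).
$$

*The local spectral measure of the conditioned field in $(-1,1)$ concentrates on these two values.*

A typical deep dip is thus an overlap of two counter-propagating solitons and radiation. Each of the two solitons is less than half deep. That an even notch generates soliton pairs is known [13]; Theorem 3 identifies the notch that equilibrium selects.

Reference [1] proposed counting dips deeper than 90% at the edge of a trapped cloud. Applied to a uniform quasicondensate, that threshold gives $r^2=0.1$, $E_d\simeq1.44$ and $E_s\simeq2.28$. The dips then outnumber the solitons of that depth by about $e^{0.83/T}$, to exponential accuracy. A typical one contains two solitons that are each only 28% deep.

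In summary, thermal solitons of the uniform classical field are permanent, their velocity is known exactly at all temperatures, and depth in a snapshot does not identify them. The results concern the integrable equation (1). We do not treat the traps, transverse modes or cutoff in the simulations of Ref. [1], or quantum fluctuations. Nor do we prove a Gaussian limit or a matching lower bound in Theorem 1(c).

---

# Supplementary material

### Thermal states

Let $h=-T\partial_\psi\partial_{\bar\psi}+(\rho-\mu)^2/T$ act on the complex $\psi$-plane. Its ground state is $\varphi$, with energy $e_0$ and spectral gap $\Delta>0$. As a function of $x$, the Gibbs field is the stationary, reversible, ergodic diffusion with generator $-\varphi^{-1}(h-e_0)\varphi$ [14].

The ground state decays with leading exponent $-2\rho^{3/2}/(3T)$. In particular, $\varphi$ and its derivatives in $\rho$ and $\mu$ are $O(e^{-0.6\rho^{3/2}/T})$. The local maximum $M_x=\max_{[x,x+1]}|\psi|$ has all moments.

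Thermal states exist. On a ring the Gibbs measure is invariant under (1) [15], and it converges to the measure above as the ring grows. Spatial increments obey Brownian moment bounds. Smoothing on the scale $|t|^{2/5}$ and using (1) bounds time increments by $C|t|^{1/5}$ in every $L^k$. Kolmogorov's criterion gives a limit point, which is a thermal state. Uniqueness is not needed.

The scaling $\psi\mapsto T^{1/3}\psi(T^{1/3}x,T^{2/3}t)$ preserves the form of (4), so we set $T=1$ until Theorem 1 is proved. Write $f=e^{(\ell+i\theta)/2}$ and $w=\psi e^{-i\theta}=a+ib$. Then (2) becomes

$$
\ell_x=2a,\qquad\theta_x=2\lambda+2b .\qquad\text{We also define }u=4\lambda+2b . \tag{S1}
$$

### The decaying solution at fixed $\lambda$

**Lemma 1.** *For every real $\lambda$, $F(-2i\lambda)\ne0$, and the Lyapunov exponent of (2) equals $\kappa(\lambda)>0$. For the solution decaying at $+\infty$,*

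$$
\langle\ell_x\rangle=-2\kappa,\qquad\langle u\ell_x\rangle=-2\kappa v .
$$

*The autocovariances of $\ell_x$ and $u\ell_x$ decay exponentially, uniformly for $\lambda\in I$.*

*Step 1: moment equations.* Put $z=-2i\lambda$, $m=-e^{i\theta}$, $y=\bar\psi m=-a+ib$ and $\sigma=-x$. Then $m_\sigma=\psi+zm-\bar\psi m^2$. The pair $(\psi,m)$ is Markov in $\sigma$. Since $m$ lies on a circle, the pair has a stationary, phase-invariant law. Take any such law.

For a phase-invariant weight $Y$ depending on the state at $\sigma=0$, let

$$
g_n(\sigma,\psi)=\varphi\,\langle Y\,m(\sigma)^n\mid\psi(\sigma)=\psi\rangle .
$$

Itô's formula gives

$$
\partial_\sigma g_n=-(h-e_0)g_n+n(\psi g_{n-1}+zg_n-\bar\psi g_{n+1}). \tag{S2}
$$

For $n\ge1$, $g_n$ has angular momentum $n$ and is therefore orthogonal to $\varphi$. Let $\mathcal N_N=\sum_{n=1}^N\|g_n\|^2/n$ and $c_n=\operatorname{Re}(g_n,\psi g_{n-1})$. Because $z$ is imaginary, the sum telescopes:

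$$
\tfrac12\partial_\sigma\mathcal N_N\le-\Delta\mathcal N_N+c_1-c_{N+1}. \tag{S3}
$$

Suppose that $\|(1+|\psi|)g_n\|$ is uniformly bounded. Then $|c_{N+1}|\le C\|g_{N+1}\|$. For a stationary solution, (S3) first gives $\mathcal N_\infty<\infty$. Hence $c_{N+1}\to0$ along a subsequence, and

$$
\Delta\mathcal N_\infty\le c_1 . \tag{S4}
$$

It follows that such stationary solutions are determined by $g_0$, because a difference of two has $c_1=0$.

For $Y=1$ we have $g_0=\varphi$, and the $g_n$ with $n\ge1$ cannot all vanish. So (S4) gives $\operatorname{Re}\langle y\rangle>0$. Since $\partial_\sigma\ln|f|=\operatorname{Re}y$, the Lyapunov exponent is positive.

By Oseledets' theorem there is a unique decaying direction at $+\infty$. It depends only on the field to the right, so it defines a stationary law of the kind just considered. We use that law from now on. The Lyapunov exponent is then $\operatorname{Re}\langle y\rangle$.

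*Step 2: the stationary solution.* Put $e=e_0-\mu^2$. On radial functions, the Laplace transform turns $h-e_0$ into

$$
A_s=\partial_s^2-(s^2+2\mu)\partial_s-(s+e),
$$

so $A_sF(s)=0$. Let $G_n(s)=\int_0^\infty\bar\psi^ng_ne^{s\rho}d\rho$. Testing the stationary form of (S2) against $\bar\psi^ne^{s\rho}$ gives

$$
A_sG_n=n\big[G_{n-1}'+(s+z)G_n-G_{n+1}\big]. \tag{S5}
$$

Conversely, for rapidly decaying $g_n$, (S5) implies the stationary form of (S2) by Fourier inversion.

The generating function $\sum G_n\tau^n/n!$ must thus be annihilated by

$$
\mathcal D=A_s-\tau\big[\partial_s+(s+z)\partial_\tau-\partial_\tau^2\big].
$$

This operator separates in parabolic coordinates, like the integrable quartic potential of Ref. [16]. Define $\xi,\eta$ by $\xi+\eta=s+z$ and $(\xi-z)(\eta-z)=-\tau$. Then $\partial_\xi=\partial_s-(\eta-z)\partial_\tau$, and symmetrically for $\eta$. Substitution gives

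$$
(\xi-z)A_\xi-(\eta-z)A_\eta=(\xi-\eta)\mathcal D .
$$

Hence $\partial_\tau^n[F(\xi)F(\eta)]_{\tau=0}$ solves (S5). It is the Laplace transform of $V_0=F(z)\varphi$ for $n=0$, and for $n\ge1$ of

$$
V_n(\rho)=\int_\rho^\infty\!d\rho_1\!\int_0^\rho\!d\rho_2\,(\rho_1-\rho_2)\frac{[(\rho_1-\rho)(\rho-\rho_2)]^{n-1}}{(n-1)!}\,\varphi(\rho_1)\varphi(\rho_2)\,e^{z(\rho_1+\rho_2-\rho)} . \tag{S6}
$$

To verify this, symmetrize the double integral for $F(\xi)F(\eta)$ and use

$$
(2k^{-1}\partial_k)^n\cosh kc=\frac{c}{(n-1)!}\int_{-c}^c(c^2-x^2)^{n-1}e^{kx}dx ,
$$

with $k^2=(s-z)^2+4\tau$ and $c=(\rho_1-\rho_2)/2$.

Since $\sqrt\rho\,(\rho_1-\rho)\le0.4\rho_1^{3/2}$,

$$
\sum_{n\ge1}\rho^{-n/2}|V_n|\le C\sqrt\rho\int_\rho^\infty\rho_1e^{\sqrt\rho(\rho_1-\rho)}\varphi(\rho_1)\,d\rho_1\le Ce^{-0.1\rho^{3/2}} . \tag{S7}
$$

So the uniqueness statement of Step 1 applies to $V_n/\bar\psi^n$.

The transform of $V_1$ is

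$$
P(s,z)=\frac{N(s,z)}{s-z},\qquad N=F'(s)F(z)-F(s)F'(z).
$$

If $F(z)=0$, then $V_0=0$ and uniqueness forces $P=0$. That would mean $F'(z)=0$ as well, which is impossible for a nonzero solution of a second-order equation. Hence $F(z)\neq0$, and for $Y=1$ we have $\bar\psi^ng_n=V_n/F(z)$.

*Step 3: the averages.* Let $\Lambda$ send the Laplace transform of a function $V$ to $\int\varphi V\,d\rho/\int\varphi^2d\rho$. Then

$$
\Lambda A_s=0,\qquad\Lambda F=1,\qquad\Lambda F'=\langle\rho\rangle,\qquad\Lambda G_n=\langle y^n\rangle .
$$

Applying $\Lambda$ to (S5) with $n=1$ and $G_1=P/F(z)$ gives

$$
\langle y^2\rangle=2\langle\rho\rangle+2z\langle y\rangle-F'(z)/F(z). \tag{S8}
$$

Direct differentiation, using $A_sF=0$ and $A_sF'=2sF'+F$, gives $(A_z-A_s)P=-N$. Therefore the entire function $Z(z)=\Lambda P$ satisfies

$$
A_zZ=F'-\langle\rho\rangle F .
$$

Since $\partial_\mu e=-2\langle\rho\rangle$, the function $\frac12\partial_\mu F$ satisfies the same equation.

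The difference $Z-\frac12\partial_\mu F$ and its derivative are bounded for $\operatorname{Re}z\le0$, by (S6). Its Wronskian with $F$ is thus bounded there. But the Wronskian is a multiple of $e^{z^3/3+2\mu z}$, which is unbounded along $\arg z=2\pi/3$. So the difference is a multiple of $F$.

As $z\to-\infty$, $F\sim1/|z|$. Meanwhile $Z=O(z^{-2})$ by (S6), and $\partial_\mu F=O(z^{-2})$ because $\varphi(0)=1$. The multiple is therefore zero, and

$$
\langle y\rangle=\tfrac12\partial_\mu\ln F(z).
$$

This identifies the Lyapunov exponent with $\kappa$. Moreover $ua=-4\lambda\operatorname{Re}y-\operatorname{Im}y^2$, so (S8) gives

$$
\langle ua\rangle=\operatorname{Im}\frac{F'(z)}{F(z)}=\tfrac12\partial_\lambda\ln|F(-2i\lambda)|=-\kappa v .
$$

*Step 4: correlations.* Take for $Y$ either $\ell_x$ or $u\ell_x$, minus its mean. Then $g_0\perp\varphi$, so $\|g_0\|\le Ce^{-\Delta\sigma}$ and

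$$
\|\psi g_0\|^2\le\|g_0\|\,\|\rho g_0\|\le Ce^{-\Delta\sigma}.
$$

Since $Y$ is a polynomial in $y$ and $\bar y$, (S7) gives $\mathcal N_\infty(0)\le C_I$.

In (S3) use $2c_1\le\Delta\mathcal N_N+\|\psi g_0\|^2/\Delta$. This bounds $\mathcal N_N$ uniformly in $N$, so $\int_0^\sigma\|g_{N+1}\|\,d\sigma'\to0$ along a subsequence. Consequently

$$
\mathcal N_\infty(\sigma)\le e^{-\Delta\sigma}\mathcal N_\infty(0)+\Delta^{-1}\int_0^\sigma e^{-\Delta(\sigma-\sigma')}\|\psi g_0\|^2d\sigma' ,
$$

which decays exponentially. The covariances are bounded by $C(\|g_1\|+\|g_2\|)$. ∎

### Localization

We follow the spectral averaging method [17]. We use the following form of it. For self-adjoint $L$, bounded $W\ge0$, any vector $g$ and any Borel function $G\ge0$,

$$
\int_0^1\big(W^{1/2}g,\,G(L+sW)\,W^{1/2}g\big)\,ds\le C\|g\|^2\int G\,d\lambda . \tag{S9}
$$

Let $W=\frac12\mathbf 1_{[0,1]}$ and $\psi_s=\psi\exp(2is\int_{-\infty}^xW)$. A gauge transformation maps $L[\psi_s]$ to $L[\psi]+sW$.

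Given $|\psi|$, the phase of $\psi$ has independent Gaussian increments. The Cameron–Martin formula therefore gives, for any $\Phi\geq0$,

$$
\langle\Phi(\psi)\rangle=\langle\Phi(\psi_s)D_s\rangle,\qquad D_s=\exp\Big(-2sJ-s^2\int_0^1\rho\,dx\Big),\qquad J=\int_0^1\rho\,d\arg\psi .
$$

Conditionally on $|\psi|$, $J$ is a centred Gaussian of variance $\frac12\int_0^1\rho\,dx$. Hence $\sup_{0\le s\le1}D_s\le e^{2|J|}$ has all moments.

*Proof of Theorem 1(a).* Let $B(\psi)$ be the set of $\lambda$ for which, on one of the two half-lines, the Oseledets exponents of (2) fail to exist or differ from $\pm\kappa(\lambda)$. By Lemma 1 and Fubini's theorem, $B$ almost surely has Lebesgue measure zero. It is unchanged by translations and by the twist $\psi\mapsto\psi_s$.

By (S9), $\mathbf 1_B(L+sW)W^{1/2}=0$ for almost every $s$. The change of measure then gives $\mathbf 1_B(L)\mathbf 1_{[0,1]}=0$ almost surely. Translations give $\mathbf 1_B(L)=0$.

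For a unit vector $g$ in the range of $\mathbf 1_I(L)$, we have $|g_x|\le|Lg|+|\psi||g|$, and hence $|g(x)|^2\le C_I(1+M_x)$. This bound grows at most polynomially in $x$. Shnol's theorem [17] therefore supplies a polynomially bounded solution of (2) for spectrally almost every $\lambda$. Outside $B$, such a solution decays at rate $\kappa$ in both directions. So the spectrum is pure point. The same bound gives

$$
\sum_{\lambda_j\in I}p_j(x)\le C_I(1+M_x), \tag{S10}
$$

and thus $n(I)<\infty$.

Finally, suppose that a unit vector $g$ supported in a window satisfies $\|(L-\lambda)g\|\le\frac12\operatorname{dist}(\lambda,\partial I)$ for some $\lambda$ inside $I$. Then $(g,\mathbf 1_I(L)g)\ge3/4$, so

$$
\sum_{\lambda_j\in I}\int_{\rm window}p_j\,dx\ge\tfrac34 . \tag{S11}
$$

A truncated plane wave is such a vector when $\psi$ is small on a long window. This event has positive probability, so $n(I)>0$. ∎

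The next lemma transfers estimates at fixed $\lambda$ to the random eigenvalues.

**Lemma 2.** *Let $G(\psi,\lambda)\ge0$ be phase invariant and depend on $\psi$ only through its restriction to $[1,\infty)$. Then*

$$
\big\langle(1+|u(0)|)\,G\big\rangle_I\le C_I\int_I\langle G(\psi,\lambda)^2\rangle^{1/2}d\lambda .
$$

*Proof.* Put $\Phi=(1+M_0)\sum_{\lambda_j\in I}p_j(0)G(\psi,\lambda_j)$, and note that $|u(0)|\le C_I(1+M_0)$. Neither $G$ nor $M_0$ is changed by the twist.

Choose $\delta=c_I/(1+M_0)$ with $c_I$ small. Every eigenfunction of $L+sW$ with eigenvalue in $I$ then obeys $|f(0)|\le2|\delta^{-1}\int_0^\delta f\,dx|$. Applying (S9) to $g=(\delta^{-1}\mathbf 1_{[0,\delta]},0)$ gives

$$
\int_0^1\Phi(\psi_s)\,ds\le C_I(1+M_0)^2\int_IG\,d\lambda .
$$

Multiply by $\sup_sD_s$, average, and use the Cauchy–Schwarz inequality. ∎

### Time evolution

For smooth fields, the second Lax equation is

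$$
f_t=-i(2\lambda^2+\rho-\mu)f+(i\psi_x-2\lambda\psi)\bar f .
$$

Using $e^{-i\theta}\psi_x=w_x+i\theta_xw$, it becomes

$$
\theta_t=2a_x-2ub-2(2\lambda^2+\rho-\mu),\qquad \ell_t+u\ell_x+u_x=0 . \tag{S12}
$$

The second equation is the continuity equation $p_t+(up)_x=0$ for $p=e^\ell$. We must justify it for thermal fields, which are not differentiable.

**Lemma 3.** *Almost surely, every eigenvalue of $L$ at any one time is an eigenvalue at all times. Its normalized density satisfies $p_t+(up)_x=0$ weakly, and its world lines obey $\dot X=u(X,t)$.*

*Proof.* Mollify $\psi$ in $x$. The result is $C^1$ in $t$ and solves (1) up to a source that tends to zero locally uniformly.

Fix a bump $\chi\ge0$ of unit integral. At each time, the solutions of (S1) are parametrized, in a locally Lipschitz way, by $\int\chi\theta$ and $\int\chi\ell$. Evolve these two numbers by the $\chi$-averages of (S12), moving the derivatives in $a_x$ and $u_x$ onto $\chi$. These ordinary differential equations contain no derivative of $\psi$. They have global solutions that converge as the mollifier is removed.

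Let $d_\theta$ and $d_\ell$ be the amounts by which the two equations (S12) fail for the mollified field. The zero-curvature identity gives

$$
\partial_xd_\theta=-2a\,d_\theta+o(1),\qquad\partial_xd_\ell=2b\,d_\theta+o(1),
$$

where $o(1)$ is proportional to the source. By construction $\int\chi d_\theta=\int\chi d_\ell=0$. So both defects tend to zero locally uniformly. In the limit, any initial solution of (S1) extends to all times and satisfies the continuity equation weakly.

Next we show that the norm is conserved. Put $U_R(t)=\max_{|x|\le2R}|u|$. We have $|u|\le4|\lambda|+2|\psi|$ and $\langle\max_{|x|\le2R}|\psi|\rangle=O(\sqrt R)$. By the Borel–Cantelli lemma, almost surely $\int_{-t}^tU_R\,dt'=o(R)$ along $R=2^k$, for all $t$ and $\lambda$.

Test the continuity equation with a cutoff that shrinks at speed $U_R$. For large $R=2^k$ this gives

$$
\int_{|x|\le R}p(x,t)\,dx\le\int p(x,0)\,dx .
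$$

Reversing time shows that $\int p$ is conserved. The same growth bound excludes a flux from infinity, so $\partial_t\int_{-\infty}^xp=-up$. Since $p>0$, the level curves are $C^1$ and obey $\dot X=u$. ∎

### World lines

*Proof of Theorem 1(b,c).* The world lines carry the measure $p_j(x,0)dx$ to $p_j(x,t)dx$. In (3), average the starting point over $[0,1]$. Split according to the unit cell in which the world line ends, translate that cell back to $[0,1]$, and sum. By stationarity in space and time, the result is again (3). Thus the map

$$
(\psi,\lambda_j)\mapsto\big(\psi(\cdot+X(t),\cdot+t),\lambda_j\big)
$$

preserves $Q_I$. This proves the first statement of (c). By (S10), $\dot X=u$ is integrable, so Birkhoff's theorem shows that $X(t)/t$ converges almost surely.

To identify the limit, take a smooth bump $\chi\ge0$ of unit integral supported in $(1,2)$. For $S\ge1$ put $\chi_S(x)=\chi(x/S)/S$. With $x$ measured from $X(t)$, define

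$$
\begin{aligned}
\alpha_S&=\int\chi_S(\ell_x+2\kappa)\,dx,\\
\beta_S&=\int\big[\chi_S(u\ell_x+2\kappa v)-\chi_S'u\big]dx,\\
\Gamma_S&=\int\chi_S(\ell+2\kappa x)\,dx .
\end{aligned}
$$

Equation (S12) gives $\dot\Gamma_S=-2\kappa(\dot X-v)+\dot X\alpha_S-\beta_S$. Hence

$$
2\kappa\,[X(t)-vt]=\Gamma_S(0)-\Gamma_S(t)+\int_0^t(\dot X\alpha_S-\beta_S)\,dt' . \tag{S13}
$$

An eigenfunction is the solution that decays at $+\infty$. So $\alpha_S$, $\beta_S$ and $\Gamma_S-\ell(1)$ depend only on $\lambda$ and on the field in $[1,\infty)$. At fixed $\lambda$, Lemma 1 bounds their root mean squares by $CS^{-1/2}$, $CS^{-1/2}$ and $CS^{1/2}$, respectively. Lemma 2 then gives

$$
\langle|\dot X\alpha_S|+|\beta_S|\rangle_I\le C_IS^{-1/2},\qquad\langle|\Gamma_S-\ell(1)|\rangle_I\le C_IS^{1/2}.
$$

By invariance of $Q_I$, these bounds hold at every time.

Choose $S=t$. The right side of (S13) has mean absolute value at most $C_I\sqrt t$, apart from the two values of $\ell(1)$. Each of those is a finite random variable whose law does not depend on $t$. Since $\kappa$ is bounded below on $I$, Markov's inequality proves (c).

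It follows that the Birkhoff limit is $v(\lambda_j)$. This holds for every $j$ and almost every starting point. World lines of one soliton cannot cross, so it holds for all starting points. Together with Lemma 3, this proves (b). ∎

### Low temperatures

We now restore $T$ and set $\mu=1$.

**Lemma 4.** *As $T\to0$, the Gibbs measure obeys a large deviation principle on continuous functions, with the locally uniform topology. The speed is $1/T$, and the rate function $H$ has compact level sets. For large $M$, $\Pr(M_0>M)\le CT^{-1}e^{-cM^2/T}$.*

*Proof.* In this proof, normalize $\varphi$ in $L^2(\mathbb C)$. On $[-R,R]$, take Wiener measure with $\langle|d\psi|^2\rangle=T\,dx$ and a Lebesgue-distributed starting point. The Gibbs measure has, relative to it, the density

$$
\varphi(\psi(-R))\,\varphi(\psi(R))\,\exp\Big[2Re_0-T^{-1}\int_{-R}^R(\rho-1)^2dx\Big].
$$

A radial trial function of width $\sqrt T$ gives $0\le e_0\le C$. The Feynman–Kac formula over unit length then gives $\varphi\le CT^{-1/2}$. For $|\psi|\ge3$ it gives $\varphi\le CT^{-1/2}e^{-c|\psi|^2/T}$, because the path must either move by $|\psi|/2$ or pay the potential energy. These bounds imply the tail estimate.

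Also $\langle(\rho-1)^2\rangle\le CT$. By radial symmetry and the bound on $\varphi$, the integral of $\varphi$ over any fixed disc centred on the unit circle is at least $c\sqrt T$.

Schilder's theorem and Varadhan's lemma [18] now give the upper bound on each window, with rate equal to the energy in that window. Letting $R\to\infty$ gives $H$.

For the lower bound near a field of finite energy, choose $R$ so large that its values at $\pm R$ are close to the unit circle. Integrate the Brownian bridge lower bound over endpoints in small discs around those values. ∎

**Lemma 5.** *Suppose that $H(\psi)<\infty$, $|\lambda|<1$, and (2) has a nonzero solution with $\int|f|^2(1+x^2)^{-1}dx<\infty$. Then $H(\psi)\ge E_s(\lambda)$. Equality forces $\theta$ to be constant and $w=-S_\lambda(x-x_0)$ for some $x_0$.*

This is a consequence of the trace formulas of Ref. [11] for rapidly converging fields. The proof below uses double commutation [19] and needs only finite energy.

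*Proof.* Finite energy implies $|w|\to1$ at infinity. Moreover

$$
w_x=-2i(\lambda+b)w+e^{-i\theta}\psi_x ,
$$

and the integral of the last term's modulus over distant unit intervals tends to zero. The unforced flow on the unit circle has one attracting point, $\nu-i\lambda$, and one repelling point, $-\nu-i\lambda$.

If $w$ did not converge to the repelling point as $x\to+\infty$, it would converge to the attracting one, and $f$ would grow exponentially. The same reasoning applies backward in $x$. Thus $w\to\mp\nu-i\lambda$ as $x\to\pm\infty$, and $p$ is integrable.

Put $q=p/\int_x^\infty p$. Then $q_x=q(q+2a)$, $q(-\infty)=0$ and $q(+\infty)=2\nu$. Define $\tilde\psi=(w+q)e^{i\theta}$. Expanding $|\psi_x|^2=(a_x-\theta_xb)^2+(b_x+\theta_xa)^2$, and likewise for $\tilde\psi$, shows that the energy density of $\tilde\psi$ minus that of $\psi$ equals

$$
\partial_x\Big\{q\Big[2(b+\lambda)^2-2\nu^2+\tfrac12(2a+q)^2+\tfrac16q^2\Big]\Big\}.
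$$

Integration gives $H(\psi)=H(\tilde\psi)+\frac83\nu^3$, which proves the inequality.

At equality, $\tilde\psi$ is a constant of modulus one. Then $w+q$ follows the unforced flow and tends to its attracting point as $x\to-\infty$, so it equals $\nu-i\lambda$ everywhere. Hence $\theta_x=0$ and $q_x=q(2\nu-q)$. This gives $q=\nu[1+\tanh\nu(x-x_0)]$, as claimed. ∎

*Proof of Theorem 2.* Take $\lambda$ inside $I$. If $\psi$ is close to $S_\lambda$ on a long window, the truncated eigenfunction of $S_\lambda$ satisfies the hypothesis of (S11). Lemma 4, followed by $\lambda\uparrow\lambda_*$, gives

$$
\liminf_{T\to0}T\ln n(I)\ge-E_s(\lambda_*). \tag{S14}
$$

For the upper bound, let $k(x)=1/[\pi(1+x^2)]$. Let $\mathcal C_K$ be the set of triples $(\psi,\lambda,\theta(0))$, with $\lambda\in I$, whose solution satisfies $\int kp\,dx\le Kp(0)$. It is closed by Fatou's lemma. Stationarity gives

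$$
Q_I(\mathcal C_K^{\,c})\le\frac1{Kn(I)}\Big\langle\sum_{\lambda_j\in I}\int kp_j\,dx\Big\rangle=\frac1K . \tag{S15}
$$

Let $\mathcal C$ be any closed set of triples. Its projection onto $\psi$ is closed, since the other two variables range over a compact set. By (S10), Hölder's inequality and Lemma 4,

$$
\limsup_{T\to0}T\ln\big[n(I)Q_I(\mathcal C)\big]\le-\inf_{\mathcal C}H . \tag{S16}
$$

Lemma 5 gives $H\ge E_s(\lambda_*)$ on $\mathcal C_K$. Taking $\mathcal C=\mathcal C_2$ and using (S14) and (S15) proves the formula for $n(I)$.

The triples in $\mathcal C_K$ with $H=E_s(\lambda_*)$ are dark solitons with eigenvalue $\lambda_*$, and they have $u=2\lambda_*$. Their centres satisfy $|x_0|\le R_0(K)$. Indeed, their normalized $p(0)$ decays exponentially in $|x_0|$, while $\int kp$ decays only as $x_0^{-2}$.

A closed subset of $\mathcal C_K$ that avoids these triples has $\inf H>E_s(\lambda_*)$, by compactness of the level sets. By (S14) and (S16), its $Q_I$-probability tends to zero.

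Choose $K=2/\epsilon^2$ and apply this to the triples that are not visible. For small $T$, the soliton fails to be visible at $t=0$ with probability at most $\epsilon^2$. By invariance of $Q_I$ and Birkhoff's theorem, the long-time fraction of invisibility exists and has mean at most $\epsilon^2$. Markov's inequality gives the visibility statement.

The same argument, with $K$ arbitrary, shows that $u(0)\to2\lambda_*$ in $Q_I$-probability. The tail estimate of Lemma 4, together with (S10) and (S14), upgrades this to convergence in mean. Since $v(\lambda_j)$ is the time average of $u$ along the world line,

$$
\langle|v(\lambda_j)-2\lambda_*|\rangle_I\le\langle|u(0)-2\lambda_*|\rangle_I\to0 .\qquad∎
$$

### Density dips

*Proof of Theorem 3.* The energy density is at least $2\,|1-\rho|\,\big|\partial_x|\psi|\big|$. A field of finite energy whose modulus reaches $r$ therefore has

$$
H\ge4\int_r^1(1-s^2)\,ds=E_d(r).
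$$

Equality requires a constant phase and $\partial_x|\psi|=\pm(1-\rho)$ on the two sides of the minimum. These fields are exactly the stated cusps. Since $E_d$ is continuous in $r$, Lemma 4 gives both the probability and the concentration. The inequality $E_d(r)<E_s(r)$ is equivalent to $4-3r^2-r^3<4(1+r)^3$, which holds for $r>0$.

To find the eigenvalues, take $\omega=x_0=0$ and write $f=f_1+if_2$ with $f_1,f_2$ real. For $\lambda\ne0$, Eq. (2) reduces to

$$
-f_1''+(\psi^2+\psi')f_1=\lambda^2f_1 .
$$

Put $c=\operatorname{artanh}r$. The potential is $1$ for $x>0$ and $1-2\operatorname{sech}^2(c-x)$ for $x<0$. The decaying solutions on the two sides are $e^{-\nu x}$ and $e^{\nu x}[\nu+\tanh(c-x)]$.

Matching logarithmic derivatives at the origin gives

$$
2\nu(\nu+r)=1-r^2 .
$$

Its only positive root is $\nu_d$, and $\nu_d^2<1/2$. For $\lambda=0$ the solutions are built from $\exp(\pm\int\psi)$, and none is square integrable.

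Finally, $L$ is in the limit-point case at both ends. Its Weyl functions, and hence its local spectral measures, are therefore continuous under locally uniform convergence of $\psi$. This transfers the two eigenvalues to the conditioned thermal field. ∎
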